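# Endoscopic transfer to exceptional groups after cyclic base change

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split simply connected exceptional group over a totally imaginary number field, and let $H$ be a split elliptic endoscopic group of $G$. Automorphic representations of $H$ should transfer to $G$, but their contribution to the stabilized trace formula might be cancelled by other terms. We prove the transfer, after a cyclic base change of degree at most $12$ and a twist by a character of order at most $6$, for cuspidal representations of $G$-regular integral weight whose Galois representations have Zariski dense image. No condition is imposed at the finite places. The new tool is a separation of the terms of the twisted trace formula by means of the rationality of Hecke eigenvalues.

## 0. Introduction

### 0.1. Endoscopic transfer

Let $G$ be a split semisimple group over a number field $F$. Let $s$ be a semisimple element of the dual group $\hat G$ whose connected centralizer $\hat H$ is semisimple. The split group $H$ dual to $\hat H$ is an elliptic endoscopic group of $G$. Langlands' principle of functoriality contains the following statement.

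**CONJECTURE.** *For every cuspidal automorphic representation $\tau$ of $H(\mathbb A_F)$, there is an automorphic representation of $G(\mathbb A_F)$ whose Satake parameters are almost everywhere the images of those of $\tau$.*

This conjecture is one of the main reasons for the fundamental lemma. That lemma was proved for unitary groups by Laumon and Ngô [L-N] and in general by Ngô [Ngo]. Its weighted forms are due to Chaudouard and Laumon [C-L] and to Halleck-Dubé [HD]. One therefore has the stabilization
$$I^G_{\rm disc}(f)=S^G_{\rm disc}(f)+\sum_{H\ne G}\iota(G,H)\,S^H_{\rm disc}(f^H).$$
The conjecture does not follow, because the contribution of $\tau$ could be cancelled by other terms. In particular, the coefficients of $S^G_{\rm disc}$ are not known to be positive.

We prove the following potential form of the conjecture. The precise statement is Theorem 1.4.1.

**THEOREM.** *Let $F$ be totally imaginary and $G$ simply connected of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$. Suppose that the infinitesimal character of $\tau$ is integral and $G$-regular, and that $\tau$ has Galois representations with Zariski dense image in the adjoint group of $\hat H$. Then there are infinitely many cyclic extensions $E/F$ of degree at most $12$, each with a Galois character $\eta$ valued in the centre of $\hat H$, such that the Satake parameters of $\tau$, base changed to $E$ and twisted by $\eta$, are those of a cuspidal representation of $G(\mathbb A_E)$.*

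For example, suitable everywhere unramified cusp forms on $\mathrm{GL}(9)$ give cusp forms on $E_8$ over cubic extensions (Corollary 1.5.1). When $H\ne G$, the representations obtained are Galois invariant but are not base changes. So cyclic descent can fail even for a group with trivial centre and trivial fundamental group.

### 0.2. The strategy

For classical groups, Arthur [Art 3] and Mok [Mok] exclude cancellation by comparison with $\mathrm{GL}(N)$, where strong multiplicity one holds. No such comparison exists for $E_8$.

The other known method is local: one looks for places at which the terms are linearly independent. Gan [Gan] used a discrete series component in this way to construct the adjoint lift of $\mathrm{GL}(3)$ by triality. That hypothesis has since been removed ([TET]; see also [Tak]). This method cannot work when $H$ is split and every $\tau_v$ is a principal series. The local transfers are then principal series characters, which are stable, so no local test distinguishes them from a term of $S^G_{\rm disc}$.

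We use instead the twisted trace formula for a cyclic extension $E/F$, as in [A-C] and [Lab]. We apply it to a Galois invariant family of Satake parameters which does not descend to $F$. Obstructions of this kind, coming from twists by characters, appear for $\mathrm{GL}(2)$ in [L-R]. Here the obstruction is $s$ itself, and one expects only the endoscopic datum attached to $s$ to contribute.

To prove this without a theory of global parameters, we use algebraicity. Every contribution comes from a cohomological cusp form on some group, so its Hecke eigenvalues lie in a number field. On the other hand, over any number field, many Satake parameters of $\tau$ have Galois group equal to the Weyl group of $H$. Comparing these two facts leaves a single term. The statement on Galois groups is in the spirit of Serre's Frobenius tori (see [L-P]), and its proof follows the construction of generic elements by Prasad and Rapinchuk [P-R].

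### 0.3. Plan of the paper

Chapter 1 states the theorem and treats the example of $\mathrm{GL}(9)$. Chapter 2 recalls the stabilization and lists the endoscopic data for base change. Chapter 3 contains the main step, Theorem 3.3.2, which reduces the twisted trace formula to one term. Chapter 4 shows by a local positivity argument that this term is not zero. The appendix computes the Galois groups of Satake parameters.

### 0.4. Scope of the result

We do not prove the conjecture itself. Both the extension and the twist are essential to the method, and so is the algebraicity of $\tau$. The existence of Galois representations is a hypothesis on $\tau$ only. It is known, for instance, for regular algebraic representations of $\mathrm{GL}(N)$ over CM fields. No Galois representation is attached to any other automorphic form in the proof.

We use the stabilization of the twisted trace formula [M-W], and through it the twisted weighted fundamental lemma [HD].

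## 1. Statement of the theorem

### 1.1. The data

Let $F$ be a totally imaginary number field. Let $G$ be a split, simple, simply connected $F$-group of exceptional type, with split maximal torus $T$. The dual group $\hat G$ is adjoint. We write $\hat T$ for its maximal torus and $W$ for the Weyl group. The group ${\rm Aut}(\mathbb C)$ acts on $\hat T=X_*(\hat T)\otimes\mathbb C^\times$ and commutes with $W$.

For a connected reductive subgroup $\hat M\subset\hat G$ containing $\hat T$, we denote by $M$ the split $F$-group dual to $\hat M$ and by $W_M$ its Weyl group. All these groups have $T$ as a maximal torus.

Fix $s\in\hat T$ such that $\hat H=Z_{\hat G}(s)^0$ is semisimple. By the theory of Borel and de Siebenthal, the centre $Z$ of $\hat H$ is generated by $s$ and has order $N\le6$. The cases with $N$ odd are:

- $N=1$: $\hat H=\hat G$;
- $N=3$: $A_2\subset G_2$, $A_2^2\subset F_4$, $A_2^3\subset E_6$, $A_2A_5\subset E_7$, $A_8\subset E_8$, $A_2E_6\subset E_8$;
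- $N=5$: $A_4^2\subset E_8$.

Put $\bar H=\hat H/Z$ and $\bar T=\hat T/Z$. Put $n_0=N$ if $N$ is odd and $n_0=2N$ if $N$ is even.

**LEMMA 1.1.1.** *If $u\in\hat T$ satisfies $w(u)\in uZ$ for all $w\in W_H$, then $u^{n_0}=1$.*

*Proof.* The image $\bar u\in\bar T$ satisfies $\alpha^\vee(\alpha(\bar u))=1$ for every root $\alpha$ of the adjoint group $\bar H$. The kernel of $\alpha^\vee$ has order at most $2$, so $\bar u^2=1$. This kernel is trivial unless $\alpha$ lies in a factor of type $A_1$ or $B_k$. There is no such factor when $N$ is odd, and then $\bar u=1$. $\square$

### 1.2. Representations of general type

An infinitesimal character for $M(F_\infty)$ is a family of elements of $(X_*(\hat T)\otimes\mathbb C)/W_M$ indexed by the embeddings $F\to\mathbb C$. We call it *$G$-regular integral* if these elements lie in $X_*(\hat T)$ and no root of $\hat G$ vanishes on any of them.

Let $\tau$ be a cuspidal automorphic representation of $H(\mathbb A_F)$, unramified outside a finite set $S$ of finite places. For finite $v\notin S$, let $t_v\in\hat T$ represent its Satake parameter, and let $\bar t_v$ be the image of $t_v$ in $\bar T$. We say that $\tau$ is *of general type* if the following two conditions hold.

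**(a)** Its infinitesimal character is $G$-regular integral.

**(b)** For all primes $\ell$ in a set of Dirichlet density one and all $\iota:\mathbb C\simeq\overline{\mathbb Q}_\ell$, there is a continuous homomorphism
$$\rho_\iota:\Gamma_F={\rm Gal}(\bar F/F)\to\bar H(\overline{\mathbb Q}_\ell)$$
with Zariski dense image. It is unramified at each $v\notin S$ prime to $\ell$, and the semisimple part of $\rho_\iota({\rm Frob}_v)$ is conjugate to $\iota(\bar t_v)$.

We fix such a $\tau$.

### 1.3. The auxiliary extension

Let $n$ be a positive multiple of $n_0$. Let $K/F$ be a cyclic extension of degree $60n$ which is totally split at $S$ and totally ramified at some finite place $v_0\notin S$.

There are infinitely many such extensions. Indeed, take a large prime $q$ which splits completely in the field generated by $\mu_{60n}$ and the $60n$-th roots of the primes below $S$. The compositum of $F$ with the subfield of degree $60n$ of $\mathbb Q(\mu_q)$ is then suitable.

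Let $\sigma$ generate ${\rm Gal}(K/F)$, and let $E/F$ be the subextension of degree $n$. Define
$$\eta:{\rm Gal}(K/E)\to Z,\qquad\eta(\sigma^n)=s.$$
Let $x$ be a place of $E$ above a finite place $v\notin S$, with residue degree $f$. Let $\chi_v$ be the unramified character of $T(F_v)$ with parameter $t_v$. Class field theory turns $\eta$ into a character $\eta_x$ of $T(E_x)$. Put
$$\psi_x=(\chi_v\circ{\rm Nm}_{E_x/F_v})\,\eta_x.$$
If $v$ is unramified in $K$, then $\psi_x$ is unramified, with parameter
$$d_x=t_v^{\,f}\,\eta({\rm Frob}_x).$$
Finally, let $\nu$ be the infinitesimal character for $G(E_\infty)$ deduced from that of $\tau$.

### 1.4. The theorem

**THEOREM 1.4.1.** *There is a ${\rm Gal}(E/F)$-invariant cuspidal automorphic representation $\Pi$ of $G(\mathbb A_E)$ with the following properties.*

1. *For almost all $x$, $\Pi_x$ is unramified with Satake parameter $d_x$.*
2. *For every finite $x$ not above $S$, $\Pi_x$ is a subquotient of the principal series induced from $\psi_x$.*
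3. *The infinitesimal character of $\Pi$ is $\nu$.*

*If $H\ne G$, then $\Pi$ is not the weak base change of any automorphic representation of $G(\mathbb A_F)$ with the corresponding infinitesimal character.*

Taking $n=n_0$ gives the theorem of the introduction.

### 1.5. From $\mathrm{GL}(9)$ to $E_8$

Let $\pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}(9,\mathbb A_F)$ with trivial central character. At each embedding of $F$, its infinitesimal character consists of nine distinct integers with sum zero, which we call its weights. As in [BLGGT], $\pi$ is *extremely regular* if, at some embedding, distinct sets of weights of the same cardinality have distinct sums.

**COROLLARY 1.5.1.** *Let $F$ be an imaginary CM field. Assume that at no embedding do three distinct weights of $\pi$ sum to zero. Assume also one of the following conditions.*

1. *For a set of primes $\ell$ of density one, the Galois representations attached to $\pi$ in* [HLTT] *and* [Sch] *have Zariski dense image in $\mathrm{PGL}(9)$.*
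2. *$\pi$ is conjugate self-dual, extremely regular and everywhere unramified, and $F$ has no nontrivial everywhere unramified extension (for example $F=\mathbb Q(i)$).*

*Then there are infinitely many cyclic cubic extensions $E/F$, each with a cubic Hecke character $\eta$ and a cuspidal representation $\Pi$ of $E_8(\mathbb A_E)$, such that, up to finitely many Euler factors,*
$$L(z,\Pi,{\rm Ad})=L(z,\pi_E,{\rm Ad})\,L(z,\pi_E,\wedge^3\otimes\eta)\,L(z,\pi_E,\wedge^6\otimes\eta^2).$$

*Proof.* Take $\hat H=\mathrm{SL}(9)/\mu_3$, so that $\mathfrak e_8=\mathfrak{sl}_9\oplus\wedge^3\oplus\wedge^6$. Pulling cusp forms back along the isogeny $H\to\mathrm{PGL}(9)$ gives a cuspidal $\tau$ whose parameters are the images of those of $\pi$. The condition on the weights says that (a) holds. Under condition 1, the theorem applies with $n=3$.

It remains to see that condition 2 implies condition 1. By [BLGGT, Theorems 2.1.1 and 5.5.2], the Galois representations are unramified outside $\ell$, crystalline above $\ell$, and irreducible for a set of $\ell$ of density one. A crystalline representation with finite image is unramified. So the component group of the Zariski closure of the image defines an everywhere unramified extension of $F$, and is trivial.

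A proper connected irreducible subgroup of $\mathrm{PGL}(9)$ lies in a conjugate of $\mathrm{SO}(9)$ or of $\mathrm{PGL}(3)\times\mathrm{PGL}(3)$. The Hodge–Tate cocharacters factor through the Zariski closure. In either case two different pairs of weights would have the same sum at every embedding, which is excluded. $\square$

## 2. The stable trace formula for base change

### 2.1. The stabilization

Let $\tilde R$ be a twisted space under a quasi-split semisimple $F$-group $R$. Let $\Sigma$ be a sufficiently large finite set of places, containing the infinite ones. Fix an infinitesimal character $\lambda$ and a family $c=(c_v)_{v\notin\Sigma}$ of Satake parameters. We write $I^{\tilde R}_{\lambda,c}$ for the corresponding component of the discrete part of the trace formula. It is a distribution on $\tilde R(F_\Sigma)$.

A linear combination of irreducible characters is called *locally finite* if, for each compact open subgroup at the finite places, only finitely many of its terms have fixed vectors. We use the following results ([M-W, Chapter X, Theorem 8.1]; [Art 2] and [Art 3, §3.3] in the untwisted case).

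**(S1)** The distribution $I^{\tilde R}_{\lambda,c}$ is a locally finite combination of twisted characters of automorphic representations which are unramified outside $\Sigma$ and have parameters $(\lambda,c)$. In the untwisted case, if $(\lambda,c)$ comes from no cuspidal representation of a proper Levi subgroup, it is the character of the $(\lambda,c)$-part of the cuspidal spectrum.

**(S2)** One has
$$I^{\tilde R}_{\lambda,c}(\varphi)=\sum_{\mathbf G'}\iota(\tilde R,\mathbf G')\sum_{(\lambda',c')\mapsto(\lambda,c)}S^{\mathbf G'}_{\lambda',c'}(\varphi^{\mathbf G'}).$$
Here $\mathbf G'$ runs over the classes of relevant elliptic endoscopic data unramified outside $\Sigma$. The constants $\iota$ are positive, $\varphi^{\mathbf G'}$ is a transfer of $\varphi$, and the $S^{\mathbf G'}_{\lambda',c'}$ are stable.

**(S3)** In the untwisted case the datum $R$ has coefficient $1$, and (S2) defines $S^R_{\lambda,c}$ inductively.

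### 2.2. The endoscopic data

From now on $R={\rm Res}_{E/F}G$. Then $\hat R=\hat G^n$, and $\sigma$ acts on it by a cyclic shift $\hat\theta$. Let $\theta$ be the automorphism of $R$ dual to $\hat\theta$. It is induced by a generator of ${\rm Gal}(E/F)$. We take $\tilde R=R\theta$ and embed $\hat G$ diagonally in $\hat R$. We require $\Sigma$ to contain $S$ and the places ramified in $K$.

For $\gamma$ in the Weil group $\mathcal W_F$, define $j(\gamma)\in\mathbb Z/60n$ by $\gamma|_K=\sigma^{j(\gamma)}$. In $\hat R\rtimes(\langle\hat\theta\rangle\times\mathcal W_F)$, the element $\gamma^\flat=\hat\theta^{-j(\gamma)}\gamma$ centralizes $\hat R$ and $\hat\theta$.

**LEMMA 2.2.1.** *Let $\mathbf G'=(G',\mathcal G',\tilde s)$ be an elliptic endoscopic datum for $\tilde R$. Up to isomorphism, $\hat G'=Z_{\hat G}(s')^0$ for an element $s'\in\hat T$ of finite order, and the following hold.*

1. *Suppose that a family $c'$ for $\mathbf G'$ maps to a family $(c_x)$ for $G$ over $E$. Then for $v\notin\Sigma$ there is a semisimple $g_v\in Z_{\hat G}(s')$ which induces on $\hat G'$ the same outer automorphism as ${\rm Frob}_v$, and such that $c_x$ is conjugate to an element of $g_v^f\langle s'\rangle$.*
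2. *The data with $G'$ split are determined by the conjugacy class of $s'$, and every $s'$ with semisimple connected centralizer occurs. For these data one can identify $\mathcal G'$ with $\hat G'\times\mathcal W_F$ so that $(g_v)$ maps to $(g_v^f\,\eta'({\rm Frob}_x))$, where $\eta':{\rm Gal}(K/E)\to\langle s'\rangle$ sends $\sigma^n$ to $s'$.*

*Proof.* We use the definitions of [K-S, §2.1]. After conjugation, $\tilde s=(s',1,\dots,1)\hat\theta$ with $s'\in\hat T$. Then $\tilde s^{\,n}=s'$, and the centralizer of $\tilde s$ in $\hat R$ is $Z_{\hat G}(s')$.

The centre of $\hat R$ is trivial, so $\mathcal G'$ centralizes $\tilde s$. Its elements are therefore of the form
$$g\,\tilde s^{\,j}\gamma^\flat,\qquad g\in Z_{\hat G}(s'),\quad j\equiv j(\gamma)\bmod n,$$
where the three factors commute. Such an element acts on $\hat G'$ as $g$ does. In particular, $s'$ is a Galois invariant element of the centre of $\hat G'$. By ellipticity it has finite order.

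Take $\gamma={\rm Frob}_v$. The $f$-th power of the element above is $g^fs'^{\,jf/n}\gamma^f$. This proves 1.

If $G'$ is split, each $g$ acts on $\hat G'$ by an inner automorphism. Since $\hat G'\supset\hat T$, this forces $g\in\hat G'$, so $\mathcal G'$ is determined by $\tilde s$. Ellipticity now means that $\hat G'$ is semisimple. Then $s'$ has order at most $6$, and $\tilde s^{\,60n}=1$. The map $(g,\gamma)\mapsto g\,\tilde s^{\,j(\gamma)}\gamma^\flat$ is the required isomorphism. $\square$

We denote by $\mathbf H$ the split datum with $s'=s$. It is relevant, because elements of $T(E)$ have norms in $T(F)\subset H(F)$. It carries the parameters of $\tau$ to $(\nu,d)$.

## 3. Isolating one term

### 3.1. Rationality

The next statement is standard (see [Clo] for $\mathrm{GL}(N)$).

**PROPOSITION 3.1.1.** *Let $\hat T\subset\hat M\subset\hat G$ be as in 1.1. Let $\pi$ be a cuspidal representation of $M$ over a totally imaginary number field, with $G$-regular integral infinitesimal character. Let $g_v\in\hat T$ represent its Satake parameters. There is a number field $k\subset\mathbb C$ such that, for almost all $v$:*

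1. *$\mu(g_v)\in k$ for every character $\mu$ of $\hat M$;*
2. *the $W_M$-orbit of the image of $g_v$ in $\hat M_{\rm ad}$ is stable under ${\rm Aut}(\mathbb C/k)$.*

*Proof.* A character $\mu$ of $\hat M$ is a central cocharacter of $M$. Composing it with the central character of $\pi$ gives a Hecke character whose infinite components have the form $z^a\bar z^b$ with $a,b\in\mathbb Z$. The values $\mu(g_v)$ of this algebraic Hecke character lie in a number field. Applying this to a basis of the characters proves 1.

For 2, pull a suitable vector of $\pi$ back to the simply connected cover $M_{\rm sc}$ of the derived group. We obtain a cuspidal representation of $M_{\rm sc}$ whose Satake parameters are the images of the $g_v$. Its infinite component is unitary and has the infinitesimal character of an algebraic representation. It is therefore cohomological ([Sal], [V-Z]).

Cuspidal cohomology injects into the cohomology of the arithmetic quotient [Bor]. The latter is finite dimensional and is defined over a number field, compatibly with the Hecke operators. So the Hecke eigenvalues lie in a number field. Finally, the Satake isomorphism of $M_{\rm sc}$ is defined over $\mathbb Q$, because half the sum of the positive roots is a character of its maximal torus. $\square$

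### 3.2. Families commensurable with $\tau$

Let $(g_v)$ be a family of semisimple elements of $\hat G$, defined for almost all $v$. We call it *commensurable with $\tau$* if there is an $m\ge1$ such that $g_v^m$ is conjugate to $t_v^m$ for almost all $v$.

For $m\ge1$, put
$$Y_m=\{t\in\hat T:\ w(t^m)=t^m\text{ for some }w\in W,\ w\neq1\}.$$
This is a proper closed subset of $\hat T$.

**LEMMA 3.2.1.** *Let $(g_v)$ be commensurable with $\tau$. Let $L/F$ be a finite Galois extension and $\gamma\in{\rm Gal}(L/F)$. There are infinitely many $v$ with Frobenius $\gamma$ for which $g_v$ is not conjugate to an element of $N_{\hat G}(\hat T)\smallsetminus\hat T$.*

*Proof.* If $g$ normalizes $\hat T$ and has image $w\ne1$ in $W$, then $g^{m|W|}$ lies in $\hat T$ and is fixed by $w$. If $g_v$ is conjugate to $g$, it follows that $t_v\in Y_{m|W|}$. Now apply Proposition A.1.1. $\square$

We shall use this lemma as follows. A semisimple element which normalizes a connected reductive subgroup of maximal rank preserves a Borel pair of that subgroup, by Steinberg's theorem. If it acts by a nontrivial outer automorphism, it is therefore conjugate to an element of $N_{\hat G}(\hat T)\smallsetminus\hat T$. So a non-split endoscopic datum never produces a family commensurable with $\tau$.

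**PROPOSITION 3.2.2.** *Let $\pi$ be a cuspidal representation of $M(\mathbb A_F)$ with $G$-regular integral infinitesimal character. Suppose that its Satake parameters $g_v\in\hat T$ form a family commensurable with $\tau$. Then there are infinitely many places $v$, with Frobenius $\sigma|_E$ in $E$ and with $t_v\notin Y_{nN}$, for which some $w_0\in W$ satisfies*
$$w_0(\hat H)\subset\hat M,\qquad g_v^n=w_0(t_v^n).$$

*Proof.* Let $m$ be as in the definition of commensurability, and let $A$ be the centre of the derived group of $\hat M$. Let $k$ be given by Proposition 3.1.1, enlarged to contain $\mu_m$. Put $m'=mnN|A|$.

By Proposition A.2.1, there are infinitely many $v$ with Frobenius $\sigma|_E$ and $t_v\notin Y_{m'}$ that have the following property. For each $w\in W_H$ there are $\gamma\in{\rm Aut}(\mathbb C/k)$ and $z\in Z$ with
$$\gamma(t_v)=w(t_v)\,z.$$
After discarding finitely many such $v$, we can write $g_v=w_0(t_vu)$ with $w_0\in W$ and $u^m=1$.

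Take $w$, $\gamma$ and $z$ as above. Then $\gamma(u)=u$. By Proposition 3.1.1, $\gamma(g_v)=w'(g_v)\,a$ for some $w'\in W_M$ and $a\in A$. Setting $w''=w_0^{-1}w'w_0$, we obtain
$$w(t_v)\,z\,u=w''(t_v)\,w''(u)\,w_0^{-1}(a).\tag{$*$}$$
Raise this to the power $m'$. Since $t_v\notin Y_{m'}$, we find $w=w''$.

Thus $w_0W_Hw_0^{-1}\subset W_M$. The reflections in $W_M$ are those attached to the roots of $\hat M$, so $w_0(\hat H)\subset\hat M$.

It follows that $A\subset w_0(Z)$. Equation $(*)$ now says that $w(u)\in uZ$ for every $w\in W_H$. By Lemma 1.1.1, $u^n=1$. $\square$

**LEMMA 3.2.3.** *Every automorphic representation of $G(\mathbb A_E)$ with parameters $(\nu,d)$ is cuspidal.*

*Proof.* Otherwise $(\nu,d)$ comes from a cuspidal representation of a proper Levi subgroup $M$ over $E$. Let $\mu$ be a nontrivial character of $\hat M$. By Proposition 3.1.1 there is a number field $k\supset\mu_N$ such that, for almost all $x$, one has $\mu'(d_x)\in k$ for some $\mu'\in W\mu$.

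Apply Proposition A.2.1 to $k$. At the resulting places $d_x=t_v^ns$, and hence $\mu'(w(t_v))^n=\mu'(t_v)^n$ for all $w\in W_H$. As $\hat H$ is semisimple, no element of $W\mu$ is fixed by $W_H$. These equations therefore confine $t_v$ to a proper closed subset of $\hat T$ which does not depend on $v$. Proposition A.2.1 allows us to avoid this subset, a contradiction. $\square$

### 3.3. The reduced trace formula

**LEMMA 3.3.1.** *Let $\hat M$ be semisimple, let $\lambda$ be $G$-regular integral, and let $c$ be a family of Satake parameters for $M$ commensurable with $\tau$.*

1. *If $S^M_{\lambda,c}\ne0$, then $(\lambda,c)$ comes from a cuspidal representation of a group $M_1$ with $\hat T\subset\hat M_1\subset\hat M$.*
2. *If $(\lambda,c)$ comes from no such representation with $\hat M_1\ne\hat M$, then $S^M_{\lambda,c}$ is the character of the $(\lambda,c)$-part of the cuspidal spectrum of $M$.*

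*Proof.* Assertion 2 implies assertion 1. We prove 2 by induction on $\dim\hat M$, using (S2) and (S3) for $M$.

Non-split data contribute nothing, by Lemma 3.2.1. For a split datum, the argument of Lemma 2.2.1 shows that its subgroup of ${}^LM$ is $\hat M'\times\mathcal W_F$, with $\hat M'$ semisimple. If $\hat M'\ne\hat M$, this datum contributes nothing, by assertion 1 for $M'$. So $S^M_{\lambda,c}=I^M_{\lambda,c}$, and (S1) concludes. $\square$

Let $\mathcal A$ be the set of cuspidal representations of $H(\mathbb A_F)$, unramified outside $\Sigma$, whose parameters are carried to $(\nu,d)$ by $\mathbf H$. For $\Sigma$ large it contains $\tau$. Write $m(\pi)$ for the cuspidal multiplicity of $\pi$.

**THEOREM 3.3.2.** *For every test function $\varphi$ on $\tilde R(F_\Sigma)$,*
$$I^{\tilde R}_{\nu,d}(\varphi)=\iota(\tilde R,\mathbf H)\sum_{\pi\in\mathcal A}m(\pi)\,{\rm tr}\,\pi_\Sigma(\varphi^{\mathbf H}).$$
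*The sum on the right is a stable distribution on $H(F_\Sigma)$.*

*Proof.* Consider a nonzero term $S^{\mathbf G'}_{\lambda',c'}$ in (S2), and let $s'$ and $(g_v)$ be as in Lemma 2.2.1. Since $s'$ and $\eta$ have finite order and $f$ divides $n$, the family $(g_v)$ is commensurable with $\tau$. By Lemma 3.2.1, $G'$ is split. We use the identification of Lemma 2.2.1(2).

By Lemma 3.3.1, $(\lambda',c')$ comes from a cuspidal representation of a group $M$ with $\hat T\subset\hat M\subset\hat G'$. Let $v$ and $w_0$ be given by Proposition 3.2.2. The element $s'$ centralizes $\hat M\supset w_0(\hat H)$, so $s'\in w_0(Z)$. In particular $s'^{\,n}=1$.

Let $x$ be the place of $E$ above $v$. We have $j({\rm Frob}_v)\equiv1\bmod n$, and therefore $\eta({\rm Frob}_x)=s$ and $\eta'({\rm Frob}_x)=s'$. As $c'$ maps to $d$, there is a $w_1\in W$ with
$$w_0(t_v^n)\,s'=w_1(t_v^n\,s).$$
Raise this to the power $N$. Since $t_v\notin Y_{nN}$, we get $w_1=w_0$, and then $s'=w_0(s)$. Hence $\mathbf G'\simeq\mathbf H$.

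Every family for $\mathbf H$ which maps to $d$ is commensurable with $\tau$. By Proposition 3.2.2, if it comes from a cuspidal representation of a group $M_1$ with $\hat M_1\subset\hat H$, then $\hat M_1$ contains a conjugate of $\hat H$ and so equals $\hat H$. Lemma 3.3.1(2) now identifies each $S^H_{\lambda',c'}$ with a cuspidal character. $\square$

## 4. From the trace identity to the transfer

It remains to show that the right side of Theorem 3.3.2 is not identically zero. Its coefficients are positive, but not every function on $H$ is a transfer.

### 4.1. Contracting test functions

At a place $v$ which splits completely in $K$, twisted transfer is convolution $G(F_v)^n\to G(F_v)$ followed by ordinary transfer $f\mapsto f^H$, up to a nonzero constant. This applies to the places in $S$ and to the infinite places.

We omit discriminants from transfer factors and use normalized orbital integrals and Jacquet modules. For an ordinary split datum with its obvious $L$-embedding, the transfer factor is constant on the pairs $(t,t)$ with $t\in T(F_v)$. We always normalize this constant to be $1$.

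Let $v$ be finite, and let $P=MU$ be a parabolic subgroup of $G$ with $T\subset M$. Let $M^+$ be the set of $m\in M(F_v)$ whose eigenvalues on ${\rm Lie}\,U$ all have absolute value less than $1$. Regular elements of $M^+$ which are conjugate, or stably conjugate, in $G$ are already so in $M$.

A function $f_M\in C_c^\infty(M^+)$ has a *lift* $f\in C_c^\infty(G(F_v))$. The regular orbital integrals of $f$ agree with those of $f_M$ on $M^+$ and vanish on the classes which do not meet $M^+$. By Casselman's theorem [Cas],
$${\rm tr}\,\pi(f)={\rm tr}\,r_P(\pi)(f_M),$$
where $r_P$ is the Jacquet functor.

For $w\in W_M\backslash W/W_H$, put $\hat M_w=\hat M\cap w(\hat H)$. Together with $w(s)$, this defines a split endoscopic datum for $M$. The group $M_w$ is also the Levi factor of a parabolic subgroup $P_w$ of $H$ determined by $P$.

The stable classes of $H$ which correspond to a regular $m\in M^+$ are the disjoint union, over $w$, of those of the $M_w$. Transfer factors are compatible with passage to Levi subgroups [M-W, I.3]. So the sum of the lifts of the functions $f_M^{M_w}$ is a transfer of $f$; compare [Shi]. For this choice of $f^H$ and every irreducible $\pi$,
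$${\rm tr}\,\pi(f^H)=\sum_w{\rm tr}\,r_{P_w}(\pi)\big(f_M^{M_w}\big).\tag{4.1.1}$$

At the finite places outside $S$ we need the twisted version only for the torus. Put $E_v=E\otimes_FF_v$. Let $T(E_v)^+$ be the set of $\delta$ such that $|\alpha({\rm Nm}\,\delta)|<1$ for all positive roots $\alpha$ of $G$. A function $\varphi_T\in C_c^\infty(T(E_v)^+)$ has a lift $\varphi$ to $\tilde R(F_v)$, defined in the same way.

By descent to $T$, the transfer factor at $({\rm Nm}\,\delta,\delta\theta)$ is $\kappa_v\eta_v(\delta)$. Here $\kappa_v$ is a nonzero constant and $\eta_v=\prod_{x|v}\eta_x$. The elements of $W$ have $\theta$-fixed representatives, so the factor at $({\rm Nm}(w\delta),\delta\theta)$ is $\kappa_v\eta_v(w\delta)$, with the same constant. Hence, for a suitable choice of transfer and of measures,
$${\rm tr}\,\pi(\varphi^{\mathbf H})=\kappa_v\sum_{w\in W_H\backslash W}\ \sum_\chi\int\varphi_T(\delta)\,\chi({\rm Nm}(w\delta))\,\eta_v(w\delta)\,d\delta.\tag{4.1.2}$$
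In this formula $\chi$ runs, with multiplicity, over the characters in the Jacquet module of $\pi$ along the Borel subgroup of $H$ determined by $w$.

On the other side, the twisted form of Casselman's theorem [H-L] applies. It writes the twisted trace of $\varphi$ on a $\theta$-stable irreducible representation $\Pi$ as a linear combination of the integrals $\int\varphi_T\psi$, where $\psi$ occurs in the Jacquet module of $\Pi$ along the Borel subgroup.

### 4.2. Positive distributions have nonzero transfer

**PROPOSITION 4.2.1.** *Let $\Theta\neq0$ be a locally finite combination of irreducible characters of $H(F_S)\times H(F_\infty)$, with nonnegative coefficients and finitely many infinitesimal characters. If $\Theta$ is stable, then $\Theta(f^H)\ne0$ for some test function $f$ on $G(F_S)\times G(F_\infty)$.*

*Proof.* Suppose first that $S$ is empty, so that the groups are complex. Fix a $W$-invariant Euclidean norm. An irreducible character with Langlands parameter $\chi$ is the principal series character $I_H(\chi)$ plus a combination of characters $I_H(\chi')$ with $\|{\rm Re}\,\chi'\|<\|{\rm Re}\,\chi\|$ (see [B-W, IV.4.13]).

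Transfer sends $I_H(\chi)$ to $I_G(\chi)$, and the $I_G(\chi)$ attached to distinct $W$-orbits are linearly independent. Among the parameters of the terms of $\Theta$, choose $\chi$ with $\|{\rm Re}\,\chi\|$ maximal. The coefficient of $I_G(\chi)$ in the transfer of $\Theta$ is then positive.

Now let $S$ be arbitrary, and suppose that $\Theta(f^H)=0$ for all $f$. In the rest of the proof, parabolic subgroups are products over $v\in S$.

Choose a parabolic subgroup $Q$ of $H$, with Levi factor $L\supset T$, such that $r_Q(\Theta)\ne0$ and the centre of $L$ has maximal dimension. By positivity, $r_Q(\Theta)$ is a combination of supercuspidal characters at the places of $S$. Let $M$ be the Levi subgroup of $G$ with the same connected centre as $L$. Then $M_1=L$, and we can choose $P=MU$ so that $P_1=Q$.

Consider
$$D(f_M\otimes f_\infty)=\sum_wr_{P_w}(\Theta)\big(f_M^{M_w}\otimes f_\infty^H\big).$$
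Each $r_{P_w}(\Theta)$ is stable, by the description of lifts in 4.1. By (4.1.1), $D$ vanishes when $f_M$ is supported in $M^+$.

For arbitrary $f_M$, translate it by an element $a$ of the connected centre of $M$. The value of $D$ is then a finite combination of quasi-characters of $a$, and it vanishes for all sufficiently contracting $a$. It therefore vanishes for $a=1$. Thus $D=0$.

By the choice of $Q$, the only nonzero $r_{P_w}(\Theta)$ are those for which $M_w$ is elliptic in $M$, and they are all supercuspidal at $S$. An isomorphism between two of the data $M_w$, or an automorphism of one of them, is given by an element of $W_M$. It respects the $L$-embeddings, so it preserves transfer factors up to a constant. Our normalization makes this constant $1$.

We may therefore group the terms by isomorphism classes of data, and average over automorphisms, without introducing signs. This gives
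$$D(f_M\otimes f_\infty)=\sum_{\mathbf M'}\Theta_{\mathbf M'}\big(f_M^{\mathbf M'}\otimes f_\infty^H\big).$$
Each $\Theta_{\mathbf M'}$ is a stable nonnegative combination of characters, supercuspidal at $S$ and invariant under ${\rm Aut}(\mathbf M')$. At least one is nonzero.

We now use the following theorem ([Art 1, Proposition 3.5], [M-W, I.4.12]). For a $p$-adic group $M$, transfer maps the orbital integrals of cuspidal functions isomorphically onto the direct sum, over the elliptic data $\mathbf M'$, of the ${\rm Aut}(\mathbf M')$-invariant stable orbital integrals of cuspidal functions.

Since $D=0$, it follows that $\Theta_{\mathbf M'}(f'\otimes f_\infty^H)=0$ for every $\mathbf M'$, every cuspidal $f'$ and every $f_\infty$. Cuspidal functions separate supercuspidal representations. So the coefficient in $\Theta_{\mathbf M'}$ of each supercuspidal representation is a nonnegative combination of characters of $H(F_\infty)$ with zero transfer. By the first case all these coefficients vanish, a contradiction. $\square$

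### 4.3. End of the proof of Theorem 1.4.1

Let $\Sigma'$ be the set of finite places of $\Sigma$ outside $S$. For $v\in\Sigma'$, choose $t_v$ in its $W_H$-orbit so that $\chi_v$ occurs in the Jacquet module of $\tau_v$ along the standard Borel subgroup. Since $\eta$ is $W_H$-invariant, this choice does not affect the statement of the theorem. Let $\psi$ be the product of the $\psi_x$ over the places $x$ above $\Sigma'$.

In Theorem 3.3.2, take at $\Sigma'$ the lift of a function $\varphi_T$ on $\prod_{v\in\Sigma'}T(E_v)^+$. At $S$ and at infinity, take a function whose convolution is $f$.

Fix $f$. By 4.1, both sides are sums of quasi-characters of $\prod_{v\in\Sigma'}T(E_v)$, integrated against $\varphi_T$. Only finitely many terms are trivial on a given compact open subgroup, because this condition bounds the level of the representations concerned. Distinct quasi-characters remain linearly independent on a subsemigroup which generates the group. We may therefore equate the coefficients of $\psi$.

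By (4.1.2), the coefficient on the right is a nonzero constant times $\Theta(f^H)$, where
$$\Theta=\sum_{\pi\in\mathcal A}m(\pi)\,k(\pi)\,{\rm tr}(\pi_S\otimes\pi_\infty).$$
Here $k(\pi)\ge0$ is the number of terms in the product of the formulas (4.1.2) which give $\psi$. The terms with $w=1$ show that $k(\tau)>0$.

The combination $\Theta$ is locally finite, since $k(\pi)\ne0$ bounds the level of $\pi$ at $\Sigma'$. It is stable, because the distribution in Theorem 3.3.2 vanishes on every product function whose factor at $S\cup\infty$ has zero stable orbital integrals. By Proposition 4.2.1, we can choose $f$ with $\Theta(f^H)\ne0$.

The coefficient of $\psi$ on the left is then nonzero. By (S1), there is a $\theta$-stable automorphic representation $\Pi$ of $G(\mathbb A_E)$ with parameters $(\nu,d)$ whose Jacquet module at $\Sigma'$ contains $\psi$. It is cuspidal by Lemma 3.2.3. It satisfies 1 and 3, and it satisfies 2 by Frobenius reciprocity.

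Finally, suppose that $\Pi$ is the weak base change of an automorphic representation of $G(\mathbb A_F)$ with the corresponding infinitesimal character. Apply Proposition 3.2.2 to the cuspidal support of that representation. We find a place with $t_v\notin Y_{nN}$ at which $t_v^n$ is $W$-conjugate to $t_v^ns$. This forces $s=1$, that is, $H=G$. $\square$

## A. Appendix

Let $Y$ be a proper Zariski closed subset of $\hat T$. Enlarging it, we assume that it is stable under $W_H$ and under $Z$. The elements of $\bar H$ whose semisimple part is conjugate into $Y/Z$ then form a proper closed subset $\mathcal Y$.

### A.1. Satake parameters in general position

**PROPOSITION A.1.1.** *For every finite Galois extension $L/F$ and every $\gamma\in{\rm Gal}(L/F)$, there are infinitely many $v$ with Frobenius $\gamma$ and $t_v\notin Y$.*

*Proof.* Fix one $\rho_\iota$. As $\bar H$ is connected, every coset of $\Gamma_L$ has Zariski dense image. The elements above $\gamma$ whose image avoids $\iota(\mathcal Y)$ thus form a nonempty open set. Apply Chebotarev's theorem. $\square$

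### A.2. Galois groups of Satake parameters

**PROPOSITION A.2.1.** *Let $k\subset\mathbb C$ be a number field. There are infinitely many $v$ with Frobenius $\sigma|_E$ in $E$ and $t_v\notin Y$ such that, for every $w\in W_H$, some element of ${\rm Aut}(\mathbb C/k)$ sends $\bar t_v$ to $w(\bar t_v)$.*

*Proof.* By Proposition A.1.1, there is a place $v_1\notin S$ at which the values $\alpha(t_{v_1})$ of the roots of $\hat H$ are distinct and different from $1$. We may enlarge $k$. We assume that it contains these values, and that Proposition 3.1.1 holds for $\tau$ with this field.

Let $\ell$ be a prime as in (b) which splits completely in $k$ and does not lie below $v_0$ or $v_1$. There are infinitely many such primes. Fix $\iota$. We first show that, after conjugation, *the image of $\rho_\iota$ is an open subgroup of the split group $\bar H(\mathbb Q_\ell)$.*

By Chebotarev's theorem, the traces of ${\rm Ad}\,\rho_\iota$ lie in $\mathbb Q_\ell$. A Zariski dense subgroup of an adjoint group is definable over the field generated by its adjoint traces [Vin]. So the image lies in the $\mathbb Q_\ell$-points of a form of $\bar H$.

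The element $\rho_\iota({\rm Frob}_{v_1})$ is regular semisimple, and its root values are distinct elements of $\mathbb Q_\ell$. The Galois group of $\mathbb Q_\ell$ therefore fixes each root of its connected centralizer. This torus is split, and so is the form.

The Lie algebra of the image is an ideal, by Zariski density. It has nonzero projection to each simple factor, for the same reason. Hence the image is open.

Now choose distinct primes $\ell_w$ of this kind, indexed by $w\in W_H$, and let $\rho_w$ be the corresponding representations. Some open subgroup of $\Gamma_E$ has pro-$\ell_w$ image under each $\rho_w$. As the primes are distinct, its image under $\prod_w\rho_w$ is the product of these images. So the image of $\Gamma_E$ contains a neighbourhood of $1$ in $\prod_w\bar H(\mathbb Q_{\ell_w})$.

The inertia group at $v_0$ surjects onto ${\rm Gal}(E/F)$ and is killed by every $\rho_w$. So the coset of $\Gamma_E$ above $\sigma|_E$ has the same image as $\Gamma_E$.

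For each $w$, choose an unramified maximal torus of $\bar H$ over $\mathbb Q_{\ell_w}$ on which Frobenius acts by $w$. Let $U_w\subset\bar H(\mathbb Q_{\ell_w})$ be the set of conjugates of those strongly regular elements of this torus which lie outside $\iota(\mathcal Y)$. This set is open, and $1$ lies in its closure. By Chebotarev's theorem, there are infinitely many $v$ with Frobenius $\sigma|_E$ such that $\rho_w({\rm Frob}_v)\in U_w$ for every $w$.

For such a place, $t_v\notin Y$ and $\bar t_v$ has trivial stabilizer in $W_H$. With finitely many exceptions, the orbit $W_H\bar t_v$ is defined over $k$. So ${\rm Aut}(\mathbb C/k)$ acts on $\bar t_v$ through a subgroup of $W_H$. The Frobenius elements above $\ell_w$ show that this subgroup meets the conjugacy class of $w$, for every $w$. A subgroup of a finite group which meets every conjugacy class is the whole group. $\square$
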